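\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CA}{$C^*$-algebra}

\title{A short proof of the classification of finite simple amenable
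$\cZ$-stable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that unital finite simple separable amenable $\cZ$-stable
\CA s which satisfy the UCT are classified by the Elliott invariant. We also
show that they realize every weakly unperforated invariant and that they have
generalized tracial rank at most one after tensoring with the universal
UHF-algebra. This contains both parts of the main theorem of Gong, Lin and Niu.
The proof uses no complemented partitions of unity, no $K_1$-injectivity
theorem, no total or algebraic $K$-theory, and no range theorem beyond the one
for AF-algebras.
\end{abstract}

\section{Introduction}

A \CA\ carries topological information in its $K$-theory and measure theoretic
information in its traces. The Elliott program asks to what extent the two
together determine a simple amenable \CA. Since the classification of
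AF-algebras (\cite{E76}), the answer has been sought through existence and
uniqueness theorems for homomorphisms, followed by an intertwining argument.
As the invariant does not distinguish the Jiang--Su algebra $\cZ$ (\cite{JS})
from $\C$, one restricts attention to algebras which absorb $\cZ$.

Gong, Lin and Niu (\cite{GLN}) classified a class of such algebras which is
large enough to realize every possible invariant. Their proof combines tracial
approximation, homotopy lemmas, an asymptotic uniqueness theorem and Winter's
deformation method (\cite{W}). Their hypothesis of tracial approximation was
later shown to be automatic (\cite{EGLN}, \cite{TWW}, \cite{CETWW}).

A second proof, which needs no tracial approximation, is due to Carri\'on,
Gabe, Schafhauser, Tikuisis and White (\cite{CGSTW}). It develops
Schafhauser's use (\cite{S20}) of the trace-kernel extension of Matui and Sato
(\cite{MS}), and has three layers. Maps into the tracial quotient are
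classified by means of complemented partitions of unity (\cite{CETWW},
\cite{CETW}). Their lifts are classified by a $KK$-uniqueness theorem which
rests on $K_1$-injectivity, and which Szab\'o has since proved in general
(\cite{Sz}). The resulting obstruction is then computed from total $K$-theory
and Hausdorffized algebraic $K_1$. For the range of the invariant one appeals
to Elliott (\cite{E96}). Schafhauser (\cite{S24}) showed that the third layer
can be omitted once a single suitable embedding is known. The work closest to
ours is Gardella's recent classification of group actions (\cite{Ga}). Building
on \cite{TC} and \cite{Sz}, he prescribes a map of tracial completions, lifts it
with a given $KK$-class, and compares the lift with its reindexings.

The aim of this article is a short and complete proof of the main theorem of
\cite{GLN}, which is Theorem \ref{main} below. Its first part says that unital
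separable simple amenable $\cZ$-stable \CA s $A$ with the UCT and with
$gTR(A\otimes Q)\le1$ are classified by $\Ell(A)$. Its second part says that
every weakly unperforated invariant occurs for such an algebra. We keep the
trace-kernel framework, and our overall plan is that of \cite{S24} and
\cite{Ga}. The savings come from four arguments.

\begin{enumerate}
\item Over a $\cZ$-stable algebra, the tracial values of a system of
noncommutative polynomials form a set with convex closure. The Hahn--Banach
theorem then gives a local-to-global principle (\ref{transfer}). This replaces
complemented partitions of unity, and everything that we need from
\cite{CETW} and \cite{TC} follows quickly.
\item For an absorbing extension, the extra summand in the stable uniqueness
theorem can be removed by a permutation of coordinates (\ref{absuniq}). This
replaces $K_1$-injectivity and the uniqueness theorems of \cite{CGSTW} and
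\cite{Sz}.
\item A Mayer--Vietoris sequence provides a $KK$-class which is fixed by all
reindexings (\ref{exist}). The obstruction group never has to be computed.
\item Every invariant with torsion free $K_0$ is realized by iterating one
endomorphism of one mapping torus of AF-algebras (\ref{model}). The remaining
invariants are obtained formally from the existence theorem.
\end{enumerate}

The results which we quote are stated in \ref{KK} and \ref{quoted}. All of them
are older than \cite{GLN}. Unlike \cite{CGSTW}, we do not classify all
homomorphisms up to approximate unitary equivalence; the larger invariant is
necessary for that purpose.

Section 2 fixes notation. Section 3 contains the local-to-global principle.
Gluing along central projections comes from \cite{CETWW}, and Hahn--Banach
arguments on traces appear in \cite{Oz}. Section 4 applies the principle to the
tracial completion. Its statements are known (see \cite{CETW}, \cite{TC} and
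\cite{EvT}), and our contribution is their proofs. Section 5 treats absorbing
extensions. Section 6 classifies lifts, following \cite{S20} and \cite{CGSTW},
including their passage to $2\times2$ matrices. Section 7 gives the existence
theorem. Section 8 gives the isomorphism theorem, by a variant of the argument
of \cite{S24}. Section 9 determines the range of the invariant. There the
presentation of $K_0$ as a kernel is Elliott's (\cite{E96}), and mapping tori of
AF-algebras go back to Blackadar (\cite{B81}). Section 10 assembles the main
theorem.

\section{Preliminaries}

\begin{df}\label{inv}
Let $A$ be a unital \CA. We write $T(A)$ for its tracial states and
$\Aff(T(A))$ for the real continuous affine functions on $T(A)$. Put
$\hat a(\tau)=\tau(a)$, and let $\rho_A:K_0(A)\to\Aff(T(A))$ be the pairing.
The Elliott invariant $\Ell(A)$ consists of $K_0(A)$ with its positive cone and
the class $[1_A]$, together with $K_1(A)$, $T(A)$ and the pairing.

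A \emph{morphism of invariants} from $A$ to $B$ consists of homomorphisms
$\alpha_i:K_i(A)\to K_i(B)$ and a continuous affine map $\gamma:T(B)\to T(A)$
such that $\alpha_0[1_A]=[1_B]$ and $\rho_B(\alpha_0(g))=\rho_A(g)\circ\gamma$
for all $g$. An isomorphism of Elliott invariants is in particular an invertible
morphism.

Denote by $\cA$ the class of unital separable simple amenable $\cZ$-stable
\CA s with $T(A)\neq\emptyset$, and by $\cN$ the class of separable amenable
\CA s which satisfy the UCT. We write $Q$ for the UHF-algebra with
$K_0(Q)=\Q$, and $\cR$ for the hyperfinite II$_1$ factor. Cuntz subequivalence
is written $a\lesssim b$, and $d_\tau(a)=\lim_n\tau(a^{1/n})$.
\end{df}

\begin{df}\label{gtr}
An \emph{Elliott--Thomsen building block} is an algebra of the form
\[
\{(f,a)\in C([0,1],F_2)\oplus F_1: f(0)=\phi_0(a),\ f(1)=\phi_1(a)\},
\]
where $\phi_0,\phi_1:F_1\to F_2$ are unital homomorphisms of finite dimensional
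\CA s.

Following \cite{GLN}, a unital simple \CA\ $A$ has $gTR(A)\le1$ if the
following holds. For every finite set $\mathcal F\subset A$, every $\ep>0$ and
every nonzero $a\in A_+$, there is a nonzero subalgebra $C$, finite dimensional
or subhomogeneous with one dimensional spectrum, whose unit $p$ satisfies
\[
\|px-xp\|<\ep,\quad \dist(pxp,C)<\ep\quad(x\in\mathcal F),\qquad 1-p\lesssim a.
\]
The class $\cN_1$ consists of the unital simple $A\in\cN$ such that
$A\otimes Q$ has this property with $C$ an Elliott--Thomsen building block or
finite dimensional.

If $gTR(A)\le1$, then $T(A)\ne\emptyset$. Indeed, extend a tracial state of $C$
to a state $t$ of $pAp$. As $\mathcal F$ grows and $\ep\to0$, any cluster point
of the states $x\mapsto t(pxp)$ is a trace. This is the only consequence of the
hypothesis on $gTR$ that we shall use.
\end{df}

\begin{df}\label{seq}
Let $B\in\cA$ and put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$. Let
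$B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota_B:B\to B_\infty$ be the
inclusion of the constant sequences. It is injective on $K$-theory. The
sequences with $\|b_n\|_2\to0$ form an ideal $J$, which gives the
\emph{trace-kernel extension}
\[
0\to J\to B_\infty\xrightarrow{\ q\ }B^\infty\to0 .
\]
The bounded $\|\cdot\|_2$-Cauchy sequences form a \CA. Its image
$\cM=\cM_B\subset B^\infty$ is the \emph{tracial completion} of $B$
(\cite{Oz}). Each $\tau\in T(B)$, and the norm $\|\cdot\|_2$, extend to $\cM$
by continuity. Since contractions lift to contractions, the unit ball of $\cM$
is the $\|\cdot\|_2$-completion of the unit ball of $B$.

A \emph{reindexing} is a map $r:\N\to\N$ with $r(n)\to\infty$. It induces
endomorphisms $r^*:(b_n)\mapsto(b_{r(n)})$ of $B_\infty$ and of $B^\infty$,
which fix $B$ and $\cM$ pointwise.

By the usual diagonal argument, approximately unitarily equivalent
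homomorphisms from a separable \CA\ to $B_\infty$ are unitarily equivalent. The
same holds in a tracial ultraproduct of von Neumann algebras, with approximation
in the $2$-norm.
\end{df}

\begin{NN}\label{KK}
We use the basic theory of $KK$ as presented in \cite{Bl}. The first variable
$A$ will always be separable and amenable. For arbitrary $D$, the group
$KK(A,D)$ is the direct limit of the groups $KK(A,D_0)$ over the separable
subalgebras $D_0\subset D$. The functor $KK(A,\cdot)$ is stable and homotopy
invariant, and it takes extensions to six-term exact sequences, because these
properties pass to the limit.

Let $I$ be separable and stable. Write $\cL(H)$ for the adjointable operators on
a Hilbert $I$-module $H$, so that $\cL(I)$ is the multiplier algebra. Note that
$I\cong I\oplus I\oplus\cdots$ as Hilbert modules. Every element of $KK(A,I)$ is
the class $[\phi,\psi]$ of a \emph{Cuntz pair}, that is, of two homomorphisms
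$A\to\cL(I)$ which agree modulo $I$. One has
$[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$. The class is unchanged if one adds a
common summand to both maps, or conjugates both by one unitary.

For an extension $0\to I\to E\to A\to0$, the boundary of $[\id_A]$ in
$KK^1(A,I)=\mathrm{Ext}(A,I)$ is, up to sign, the class of the extension. It
vanishes if and only if the sum of the extension with some split extension is
split. A \emph{section} is a homomorphism $A\to E$ which splits the extension.
For two sections $s,s'$, the image of $[s,s']$ in $KK(A,E)$ is $[s]-[s']$.

For $A\in\cN$ and separable $D$ we have the UCT (\cite{RS}),
\[
0\to\mathrm{Ext}(K_*(A),K_{*+1}(D))\to KK(A,D)\to
\mathrm{Hom}(K_*(A),K_*(D))\to0,
\]
and the K\"unneth formula. A $KK$-class between two algebras in $\cN$ is
invertible if it is invertible on $K$-theory. The class $\cN$ is closed under
extensions, inductive limits, tensor products and stable isomorphism.
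\end{NN}

\begin{NN}\label{quoted}
The other results which we quote are the following.

\begin{enumerate}
\item[(a)] (\cite{JS}) The algebra $\cZ$ is unital, simple, amenable and
infinite dimensional, with a unique trace. The inclusion $\C\to\cZ$ is a
$KK$-equivalence, $\cZ\cong\cZ^{\otimes\infty}$, and $Q\cong Q\otimes\cZ$. In
particular, tensoring with $\cZ$ preserves the $K$-groups, the class of the
unit, the traces and the pairing.

\item[(b)] (\cite{R04}, with \cite{Ha}) Every $B\in\cA$ has stable rank one, and
hence cancellation of projections. It also has strict comparison: if
$a,b\in M_k(B)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$, then
$a\lesssim b$.

\item[(c)] (Standard consequences of Connes' theorem \cite{Co}; see also
\cite{CGNN}.) Let $A$ be unital, separable and amenable. Every tracial state of
$A$ is induced by a unital homomorphism $A\to\cR$. Let $N$ be a von Neumann
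algebra with a faithful normal tracial state. Then two unital homomorphisms
$A\to N$ which agree under all normal traces are approximately unitarily
equivalent in the $2$-norm. The tracial weak closure of $\cZ$ is $\cR$.

\item[(d)] (\cite{CP}) If $B$ is unital, every element of $\Aff(T(B))$ is
$\hat b$ for some $b\in B_{s.a.}$.

\item[(e)] (\cite[2.1 and 2.2]{HR}) A separable \CA\ $H$ is stable provided
that, whenever $y,e\in H_+$, $ey=y$ and $\ep>0$, there is $v\in H$ with
$\|v^*v-y\|\le\ep$ and $(v^*v)(vv^*)=0$.

\item[(f)] (\cite[Theorem 6]{EK}) Let $0\to I\to E\xrightarrow{\pi}A\to0$ be a
unital extension of separable \CA s with $I$ stable and $A$ amenable. Suppose
that, for each $c\in E\setminus I$, the algebra $\overline{cIc^*}$ contains a
stable subalgebra which is full in $I$. Then for every unital homomorphism
$\sigma:A\to\cL(I)$ there is a unitary $U:I\to I\oplus I$ such that
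$UxU^*-(x\oplus\sigma(\pi(x)))$ is compact for all $x\in E$.

\item[(g)] (\cite[Theorem 3.8]{DE}; see also \cite{L02}.) Let $A$ and $I$ be
separable, with $I$ stable, and let $(\phi,\psi)$ be a Cuntz pair with
$[\phi,\psi]=0$. Then there are a homomorphism $\sigma:A\to\cL(I)$ and unitaries
$w_n\in M_2(I)+\C1$ such that
$w_n(\phi\oplus\sigma)(a)w_n^*\to(\psi\oplus\sigma)(a)$ in norm for all $a$.

\item[(h)] (\cite[Proposition 2.3.5]{R02}) Let $\phi:A\to B$ be a unital
embedding of separable \CA s. Suppose that there are unitaries $w_n\in B$ with
$\|[w_n,\phi(a)]\|\to0$ and $\dist(w_n^*bw_n,\phi(A))\to0$ for all $a\in A$ and
$b\in B$. Then $\phi$ is approximately unitarily equivalent to an isomorphism.

\item[(i)] (\cite{E76}, \cite{EHS}, \cite[Chapter 14]{Go}) Let $\Delta$ be a
metrizable Choquet simplex and $H$ a countable torsion free abelian group. Let
$\rho:H\to\Aff(\Delta)$ be a homomorphism with dense range, and let
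$\rho(u)=1$. Then there is a unital simple AF-algebra $F$ with
$(K_0(F),[1],T(F),\rho_F)=(H,u,\Delta,\rho)$, whose nonzero positive classes are
those with $\rho(h)$ strictly positive. For unital AF-algebras $F_1$ and $F_2$
and a projection $p\in F_2$, every positive map $K_0(F_1)\to K_0(F_2)$ taking
$[1]$ to $[p]$ is induced by a homomorphism taking $1$ to $p$.
\end{enumerate}

Recall also that unital homomorphisms $\phi,\psi$ between AF-algebras which
agree on $K_0$ are homotopic. Indeed, $\psi=\Ad u_n\circ\phi$ on the $n$-th
finite dimensional stage, with $u_0=1$. The unitary $u_n^*u_{n+1}$ lies in the
relative commutant of the image of that stage, which is AF and so has a
connected unitary group. Joining the $u_n$ accordingly gives a path with
$\Ad u_t\circ\phi\to\psi$.
\end{NN}

The following form of the intertwining argument goes back to Kirchberg and
Phillips; see \cite[Theorem 4.3]{Gb}.

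\begin{lem}\label{reindex}
Let $B\in\cA$, and let $\phi$ be a homomorphism from a separable \CA\ to
$B_\infty$ (respectively, to $B^\infty$). Suppose that for every reindexing $r$
there is a sequence $u$ of unitaries in $B$ with $r^*\phi=\Ad u\circ\phi$. Then,
for some reindexing $r$ and some sequence $v$ of unitaries in $B$, the map
$\Ad v\circ r^*\phi$ takes values in $B$ (respectively, in $\cM$).
\end{lem}

\begin{proof}
Let $|\cdot|$ denote $\|\cdot\|$ (respectively, $\|\cdot\|_2$). Take a dense
sequence $(a_i)$ in the unit ball of the domain, and represent $\phi(a_i)$ by
contractions $(b_{i,n})_n$. Put
\[
d(m,n)=\inf_{u\in U(B)}\sum_i2^{-i}|ub_{i,m}u^*-b_{i,n}|.
\]
Choose $r(n)\ge n$ with $d(n,r(n))\ge\frac12\sup_{m\ge n}d(n,m)$. By hypothesis
$d(n,r(n))\to0$. So there are $n_1<n_2<\cdots$ with $d(n_k,n_{k+1})<2^{-k}$.
Choose unitaries $v_k$ successively so that
\[
\sum_i2^{-i}|v_kb_{i,n_k}v_k^*-v_{k+1}b_{i,n_{k+1}}v_{k+1}^*|<2^{-k}.
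\]
Each sequence $(v_kb_{i,n_k}v_k^*)_k$ is Cauchy, so the reindexing
$k\mapsto n_k$ and $v=(v_k)$ are as required.
\end{proof}

\section{A local-to-global principle}

Throughout this section and the next, $B\in\cA$.

\begin{df}
Let $\tau_n\in T(B)$ and let $\omega$ be a free ultrafilter on $\N$. Let
$(N,\tau)$ be the tracial ultraproduct along $\omega$ of the von Neumann
algebras $(\pi_{\tau_n}(B)'',\tau_n)$. We call $(N,\tau)$ a \emph{fibre}. The
canonical homomorphism $B^\infty\to N$ is surjective, by Kaplansky's density
theorem. Its composition with $\tau$, also written $\tau$, is called a
\emph{limit trace}. For $b=(b_n)\in B^\infty$ one has
\begin{equation}\label{limtr}
\sup\{|\tau(b)|:\tau\text{ a limit trace}\}
=\limsup_n\sup_{\tau\in T(B)}|\tau(b_n)|.
\end{equation}
In particular, $b=0$ if $\tau(b^*b)=0$ for all limit traces. By
$\|\cdot\|_2$-continuity, a limit trace agrees on $\cM$ with the extension of
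its restriction to $B$.
\end{df}

\begin{lem}\label{fibre}
Let $(N,\tau)$ be a fibre.
\begin{enumerate}
\item[\rm(1)] If $z\in N$ is central and positive and $\tau(z)=1$, then
$\tau(z\,\cdot)$ is a limit trace.
\item[\rm(2)] If $e\in N$ is a nonzero central projection, then $eN$ contains
$\cR$ unitally.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Represent $z$ by a bounded sequence of positive elements $z_n$. Since $z$ is
central, $\sup_u\|uz_nu^*-z_n\|_{2,\tau_n}\to0$ along $\omega$, where $u$ runs
over the unitaries of $\pi_{\tau_n}(B)''$. The element of least $2$-norm in the
closed convex hull of the unitary orbit of $z_n$ is central. So we may take each
$z_n$ central, with $\tau_n(z_n)=1$. Then $\tau(z\,\cdot)$ is the limit of the
traces $\tau_n(z_n\,\cdot)\in T(B)$.

(2) The algebra $B$ contains $\cZ$ unitally. The weak closure of its image in
$eN$ is $\cR$, by \ref{quoted}(c).
\end{proof}

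\begin{df}
Fix variables $x_1,x_2,\dots$. A \emph{term} over a unital \CA\ $D$ is a finite
sum of finite products of coefficients from $D$ and symbols $f(x_i)$, where
$f\in C([-1,1])$. A \emph{point} of $D$ is a sequence of self-adjoint
contractions in $D$. A term $P$ has a value $P(x)$ at each point $x$ of $D$, or
of a quotient of $D$, and these values are uniformly bounded. The adjoint of a
term is a term.
\end{df}

\begin{lem}\label{convex}
Let $P_1,\dots,P_k$ be self-adjoint terms over $B$. Then the closure of
\[
\big\{(\widehat{P_1(x)},\dots,\widehat{P_k(x)}):x\text{ a point of }B\big\}
\subset\Aff(T(B))^k
\]
is convex.
\end{lem}

\begin{proof}
It suffices to approximate the midpoint of the values at two points $x'$ and
$x''$. Only finitely many coefficients and variables occur, and
$B\cong B\otimes\cZ^{\otimes\infty}$. After an arbitrarily small perturbation we
may therefore assume that $B=B_0\otimes\cZ$, with the coefficients, $x'$ and
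$x''$ all in $B_0$. Every trace on $B$ is the product of a trace on $B_0$ and
the trace of $\cZ$.

Let $e\in\cZ$ be a positive contraction with spectral measure $\mu$. Then
$x=x'\otimes e+x''\otimes(1-e)$ is a point of $B$. Computing in
$B_0\otimes C^*(1,e)$, we obtain
\[
\widehat{P_j(x)}=\int_0^1\big(P_j(sx'+(1-s)x'')\big)^{\wedge}\,d\mu(s).
\]
The integrand is norm continuous in $s$. By Kaplansky's theorem we can choose
$e$ close in $2$-norm to a projection of trace $\frac12$ in $\cR$. Then $\mu$ is
as close as we wish to $\frac12(\delta_0+\delta_1)$ in the weak* topology.
\end{proof}

\begin{thm}\label{transfer}
Let $\mathcal E$ and $\mathcal T$ be countable sets of terms over $B^\infty$.
Suppose that, for every fibre $(N,\tau)$ and all central projections
$e_1,\dots,e_m\in N$ with sum $1$, there is a point $x$ of $N$ such that
\[
P(x)=0\quad(P\in\mathcal E),\qquad
\tau(e_iP(x))=0\quad(P\in\mathcal T,\ 1\le i\le m).
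\]
Then there is a point $x$ of $B^\infty$ such that $P(x)=0$ for all
$P\in\mathcal E$, and $\tau(P(x))=0$ for all $P\in\mathcal T$ and all limit
traces $\tau$.

In particular, a countable system of equations which is solvable in every fibre
is solvable in $B^\infty$.
\end{thm}

\begin{proof}
Replace each $P\in\mathcal E$ by $P^*P$, and each $P\in\mathcal T$ by its real
and imaginary parts. We may thus assume that $\mathcal E$ is empty and that
$\mathcal T=\{P_1,P_2,\dots\}$ consists of self-adjoint terms. Lift the
coefficients, so that $P_j$ is represented by self-adjoint terms $P_{j,n}$ over
$B$. Fix $k$ and put
\[
d_n=\inf_x\max_{j\le k}\big\|\widehat{P_{j,n}(x)}\big\|,
\]
where $x$ runs over the points of $B$. We claim that $d_n\to0$.

By \ref{convex} and the Hahn--Banach theorem, there are real measures
$\mu_{j,n}$ on $T(B)$ with $\sum_{j\le k}\|\mu_{j,n}\|\le1$ such that
\[
\sum_{j\le k}\int\widehat{P_{j,n}(x)}\,d\mu_{j,n}\ge d_n
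\quad\text{for all points $x$ of $B$}.
\]
Let $\tau_n$ be the barycentre of a probability measure which dominates
$\sum_j|\mu_{j,n}|$. The tracial functional $b\mapsto\int\hat b\,d\mu_{j,n}$
lies between $-\tau_n$ and $\tau_n$. It is therefore $\tau_n(z_{j,n}\,\cdot)$
for a central self-adjoint contraction $z_{j,n}\in\pi_{\tau_n}(B)''$.

Let $\omega$ be any free ultrafilter and let $(N,\tau)$ be the fibre given by
$(\tau_n)$ and $\omega$. The elements $z_j=(z_{j,n})_n$ are central in $N$.
Every point of $N$ lifts to a sequence of points of $B$, so
\[
\sum_{j\le k}\tau(z_jP_j(x))\ge\lim_\omega d_n
\quad\text{for all points $x$ of $N$}.
\]
Approximate $z_1,\dots,z_k$ in norm by linear combinations of central
projections $e_1,\dots,e_m$ with sum $1$. The hypothesis shows that the left
side can be made arbitrarily small. Thus $\lim_\omega d_n=0$ for every $\omega$,
which proves the claim.

Now let $k$ tend to infinity sufficiently slowly with $n$. This gives points
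$x^{(n)}$ of $B$ such that $\|\widehat{P_{j,n}(x^{(n)})}\|\to0$ for every $j$.
They represent the required point of $B^\infty$.
\end{proof}

For example, Borel functional calculus in the fibres shows that
\begin{equation}\label{exp}
\text{every unitary of $B^\infty$ is $e^{i\pi x}$ for a self-adjoint contraction
$x\in B^\infty$.}
\end{equation}
Hence every unitary of $B^\infty$ lifts to a sequence of unitaries of $B$.

\section{Maps to the tracial completion}

In this section $A$ is a unital separable amenable \CA.

\begin{thm}\label{truniq}
Let $\theta,\theta':A\to B^\infty$ be unital homomorphisms such that
$\tau\theta=\tau\theta'$ for all limit traces $\tau$. Then
$\theta'=\Ad e^{ih}\circ\theta$ for a self-adjoint element $h\in B^\infty$ which
commutes with $\theta(a)$ whenever $\theta(a)=\theta'(a)$.
\end{thm}

\begin{proof}
Let $N$ be a fibre. By \ref{fibre}(1), the two induced maps $A\to N$ agree under
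all normal traces. By \ref{quoted}(c) and the last paragraph of \ref{seq}, they
are conjugate by a unitary $u\in N$. Write $u=e^{i\pi x}$, where $x$ is a
self-adjoint contraction and a Borel function of $u$. Then, in $N$,
\[
e^{i\pi x}\theta(a)=\theta'(a)e^{i\pi x}\ \text{ for all }a,\qquad
[x,\theta(a)]=0\ \text{ whenever }\theta(a)=\theta'(a).
\]
By separability, countably many of these equations imply the rest. Apply
\ref{transfer}.
\end{proof}

\begin{thm}\label{trexist}
For every continuous affine map $\gamma:T(B)\to T(A)$ there is a unital
homomorphism $\theta:A\to\cM$ such that $\tau\theta=\gamma(\tau)$ for all
$\tau\in T(B)$.
\end{thm}

\begin{proof}
Let $A_0$ be a countable dense unital $*$-subalgebra of $A$ over $\Q[i]$. For
each self-adjoint $a\in A_0$ take a variable $x_a$ and, by \ref{quoted}(d), an
element $b_a\in B_{s.a.}$ with $\hat b_a=\hat a\circ\gamma$. Put
$L(a+ia')=\|a\|x_a+i\|a'\|x_{a'}$ for self-adjoint $a,a'\in A_0$. Let
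$\mathcal E$ express that $L$ is unital, $\Q[i]$-linear and multiplicative. By
continuity, the solutions of $\mathcal E$ give exactly the unital homomorphisms
defined on $A$. Let $\mathcal T$ consist of the terms $L(a)-b_a$.

Consider a fibre $(N,\tau)$ and nonzero central projections $e_1,\dots,e_m$ with
sum $1$. Define $\tau_i\in T(B)$ by $\tau_i(b)=\tau(e_ib)/\tau(e_i)$. By
\ref{quoted}(c) and \ref{fibre}(2), there are unital homomorphisms
$\theta_i:A\to\cR\subset e_iN$ which induce the traces $\gamma(\tau_i)$. Then
\[
\tau(\theta_i(a))=\tau(e_i)\,\gamma(\tau_i)(a)=\tau(e_i)\,\tau_i(b_a)
=\tau(e_ib_a).
\]
So $\sum_i\theta_i$ provides the point required in \ref{transfer}.

We obtain a unital homomorphism $\theta':A\to B^\infty$ such that all limit
traces vanish on the elements $\theta'(a)-b_a$. By \eqref{limtr}, this property
is preserved under reindexing. It is also preserved under unitary conjugation.
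By \ref{truniq}, each $r^*\theta'$ is conjugate to $\theta'$ by a sequence of
unitaries. Lemma \ref{reindex} now gives $\theta$.
\end{proof}

\begin{thm}\label{KM}
The pairing $K_0(\cM)\to\Aff(T(B))$ is an isomorphism, and $K_1(\cM)=0$.
\end{thm}

\begin{proof}
Applying \ref{trexist} to $A=\C^2$, we see that every $f\in\Aff(T(B))$ with
$0\le f\le1$ is $\hat p$ for a projection $p\in\cM$. So the pairing is
surjective. Note that $M_k(\cM)$ is the tracial completion of $M_k(B)\in\cA$. It
therefore remains to show that projections $p,p'\in\cM$ with $\hat p=\hat p'$
are equivalent, and that the unitary group of $\cM$ is connected.

Let $v\in p'\cM p$ be a contraction. In each fibre, $p$ and $p'$ are equivalent,
by \ref{fibre}(1). As the fibre is finite, the polar part of $v$ extends there
to a solution $w$ of
\[
w^*w=p,\qquad ww^*=p',\qquad v=w|v|.
\]
By \ref{transfer} these equations have a solution $w\in B^\infty$. It satisfies
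\[
(w-v)^*(w-v)=(p-|v|)^2\le(p-v^*v)^2.
\]
Represent $w$ by contractions $w_n\in B$. Given $\ep>0$, the contraction
$v'=p'w_np\in p'\cM p$ satisfies, for large $n$,
\[
\|v'-v\|_2\le\|p-v^*v\|_2+\ep,\qquad \|p-v'^*v'\|_2<\ep,\qquad
\|p'-v'v'^*\|_2<\ep .
\]
Start with $v=0$ and repeat this step with $\ep=2^{-1},2^{-2},\dots$. The result
is a $\|\cdot\|_2$-Cauchy sequence of contractions. Its limit in $\cM$ is a
partial isometry from $p$ to $p'$.

The unitary group $U(\cM)$ is a complete metric space under $\|\cdot\|_2$. Let
$W_n$ be the set of those $z\in U(\cM)$ for which $\|f(z)\|_2<1/n$ for some
continuous $f:\T\to[0,1]$ equal to $1$ near $-1$. This set is open, and it
contains $e^{ih}$ for all $h\in B_{s.a.}$ with $\|h\|<\pi$. So it is dense, by
\eqref{exp}.

Let $z\in W=\bigcap_nW_n$, with corresponding functions $f_n$. Choose real
continuous functions $g_n$ on $\T$ with $|g_n|\le\pi$ and
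$|g_n-\operatorname{Arg}|\le2\pi f_n$. Then $(g_n(z))$ is
$\|\cdot\|_2$-Cauchy, and its limit $h\in\cM$ satisfies $e^{ih}=z$. Thus $W$
consists of exponentials. For any $u\in U(\cM)$, Baire's theorem gives
$z\in W\cap u^*W$. Then $u=(uz)z^*$ is a product of two exponentials.
\end{proof}

\begin{cor}\label{KKM}
If $A\in\cN$, an element of $KK(A,\cM)$ is determined by the map
$K_0(A)\to\Aff(T(B))$ which it induces.
\end{cor}

\begin{proof}
By \ref{KM}, the group $K_*(\cM)$ is divisible. Let $D_1\subset\cM$ be a
separable subalgebra. Since separable algebras have countable $K$-groups, we can
choose separable subalgebras $D_1\subset D_2\subset\cdots$ of $\cM$ with two
properties. The kernel of $K_*(D_n)\to K_*(\cM)$ is sent to zero in
$K_*(D_{n+1})$, and each element of $K_*(D_n)$ becomes divisible there by every
positive integer. For $D=\overline{\bigcup_nD_n}$, the group $K_*(D)$ is
divisible and embeds in $K_*(\cM)$. So the Ext term in the UCT for $KK(A,D)$
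vanishes, and the corollary follows.
\end{proof}

\section{Uniqueness and existence theorems for absorbing extensions}

\begin{df}
Let $0\to I\to E\xrightarrow{\pi}A\to0$ be an extension of separable \CA s with
$I$ stable and $A$ amenable. We let $E$ act on $I$ by multipliers. The extension
is \emph{absorbing} if, for every Hilbert module $H\cong I$ and every
homomorphism $\sigma:A\to\cL(H)$, there is a unitary $U:I\to I\oplus H$ such
that $UxU^*-(x\oplus\sigma(\pi(x)))$ is compact for all $x\in E$.
\end{df}

The next theorem also follows from \cite{Sz}, where an asymptotic version is
proved. The approximate version is all that we need, and it has a direct proof.

\begin{thm}\label{absuniq}
Let $s$ and $s'$ be sections of an absorbing extension such that $[s]=[s']$ in
$KK(A,E)$. Then there are unitaries $u_n\in I+\C1$ with
$u_ns(a)u_n^*\to s'(a)$ for all $a\in A$.
\end{thm}

\begin{proof}
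The extension splits, so $KK(A,I)\to KK(A,E)$ is injective. Hence $[s,s']=0$.
Let $\sigma$ and $w_n$ be given by \ref{quoted}(g). On
$H=I\oplus I\oplus\cdots$ consider the representation
$\rho=s\oplus\sigma\oplus\sigma\oplus\cdots$. By absorption there is a unitary
$U:I\to H$ such that both $Us(a)U^*$ and $Us'(a)U^*$ are compact perturbations
of $\rho(a)$, for every $a$.

For $m\ge1$ define a unitary $S_m:H\to H\oplus I$ by taking out the $m$-th
coordinate:
\[
S_m(\xi_0,\xi_1,\dots)
=\big((\xi_0,\dots,\xi_{m-1},\xi_{m+1},\dots),\ \xi_m\big).
\]
Then $S_m\rho(a)S_m^*=\rho(a)\oplus\sigma(a)$. Moreover,
$S_mkS_m^*\to k\oplus0$ in norm for every compact operator $k$, since equality
holds when $k$ is supported on the first $m$ coordinates. Consequently the
unitaries $V_m=(U^*\oplus1)S_mU:I\to I\oplus I$ satisfy
\[
V_ms(a)V_m^*\to s(a)\oplus\sigma(a),\qquad
V_ms'(a)V_m^*\to s'(a)\oplus\sigma(a).
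\]
The unitaries $V_m^*w_nV_m$ lie in $I+\C1$. Put $u_n=V_{m(n)}^*w_nV_{m(n)}$ with
$m(n)\to\infty$. The elements $u_ns(a)u_n^*-s'(a)$ of $I$ then tend to zero.
\end{proof}

\begin{thm}\label{absexist}
Suppose that the extension is absorbing and that $\eta\in KK(A,E)$ satisfies
$\pi_*\eta=[\id_A]$. Then $\eta$ is the class of a section.
\end{thm}

\begin{proof}
The boundary of $[\id_A]=\pi_*\eta$ is zero. So the extension splits after a
split extension is added, and by absorption it has a section $s$. By exactness,
$\eta-[s]$ is the image of some $[\rho_+,\rho_-]\in KK(A,I)$.

On $H=\bigoplus_{n\in\Z}I$ let $\rho$ act by $\rho_-$ in the coordinates
$n\le0$ and by $\rho_+$ in the others. Let $S$ be the bilateral shift for which
$S\rho S^*$ has $\rho_+$ in coordinate $0$ and agrees with $\rho$ elsewhere.
Thus $[S\rho S^*,\rho]=[\rho_+,\rho_-]$. Choose a unitary $U:I\to I\oplus H$
such that $s_1=U^*(s\oplus\rho)U$ agrees with $s$ modulo $I$, and put
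$v=U^*(1\oplus S)U$. Then $v$ commutes with $s(A)$ modulo $I$. Since $E$ is the
pull-back of $\cL(I)$ and $A$ over $\cL(I)/I$, the map $vsv^*$ defines a section
$s'$. We have
\[
[s',s]=[vsv^*,vs_1v^*]+[vs_1v^*,s_1]+[s_1,s]
=[vs_1v^*,s_1]=[\rho_+,\rho_-].
\]
Hence $[s']=\eta$.
\end{proof}

\section{Maps to sequence algebras}

\begin{lem}\label{compare}
Let $B\in\cA$ and $x\in(B_\infty)_+$. Suppose that $\inf_\tau\tau(q(x))>0$,
where $\tau$ runs over the limit traces. Then every $y\in J_+$ is of the form
$v^*xv$ with $v\in J$.
\end{lem}

\begin{proof}
We may assume that $x$ is represented by positive contractions $x_n$. There is
$\delta>0$ such that $\tau(x_n)>2\delta$ for all $\tau\in T(B)$ and all large
$n$. For these $n$ we have $d_\tau((x_n-\delta)_+)>\delta$.

Represent $y$ by positive elements $y_n$, and choose $\ep_n\to0$ with
$\|y_n\|_2/\ep_n\to0$. Replacing $y_n$ by $(y_n-\ep_n)_+$, we obtain
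$\sup_\tau d_\tau(y_n)\to0$. By strict comparison there are $c_n\in B$ such that
the elements $y_n'=c_n^*(x_n-\delta)_+c_n$ satisfy $\|y_n'-y_n\|\to0$. Put
\[
v_n=\max(x_n,\delta)^{-1/2}(x_n-\delta)_+^{1/2}c_n .
\]
Then $v_n^*x_nv_n=y_n'$ and $v_n^*v_n\le\delta^{-1}y_n'$. So $v=(v_n)$ is as
required.
\end{proof}

\begin{df}
Let $A,B\in\cA$ and let $\theta:A\to B^\infty$ be a unital homomorphism. It is
injective, as $A$ is simple. Put $E_\theta=q^{-1}(\theta(A))$ and
$\pi=\theta^{-1}q$, so that we have an extension
\[
0\to J\to E_\theta\xrightarrow{\ \pi\ }A\to0.
\]
A \emph{lift} of $\theta$ is a unital section of this extension. Put also
\[
E'=\begin{pmatrix}E_\theta&J\\ J&J\end{pmatrix}\subset M_2(B_\infty).
\]
This is an extension of $A$ by $M_2(J)$. By the five lemma, the corner inclusion
$j:E_\theta\to E'$ induces an isomorphism on $KK(A,\cdot)$.
\end{df}

\begin{lem}\label{sepabs}
Every separable subset of $E'$ lies in a separable subalgebra $E\subset E'$
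which is an absorbing extension of $A$ by $I=E\cap M_2(J)$.
\end{lem}

\begin{proof}
For a subalgebra $D\subset E'$ write $D^+=D+\C1_2$. Let $x\in(E')^+$ be positive
and not in $M_2(J)$. Then $q(x)=\theta(a)\oplus\lambda1$, where $a\in A_+$ and
$\lambda\ge0$ are not both zero. Since $A$ is simple and $T(A)$ is compact, the
limit traces of $q(x)$ are bounded below by a positive number. So \ref{compare},
for the algebra $M_2(B)$, applies to $x$.

Choose a separable subalgebra $E_1\subset E'$ which contains the given set and
maps onto $A$. Given $E_k$, take countable dense sets $X_k$ and $Y_k$ in the
positive cones of $E_k^+$ and of $E_k\cap M_2(J)$. Consider all $x\in X_k$,
$y\in Y_k$ and rational $t>0$ with $(x-t)_+\notin M_2(J)$. For each such triple,
adjoin to $E_k$ an element $v\in M_2(J)$ with $v^*(x-t)_+v=y$. This defines
$E_{k+1}$. Put $E=\overline{\bigcup_kE_k}$. We claim that
\begin{equation}\label{large}
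y\lesssim x\ \text{ in }E^+\quad\text{for all }y\in I_+
\text{ and all positive }x\in E^+\setminus I.
\end{equation}
Indeed, take a rational $t$ with $0<t<\|q(x)\|/2$. For every large $k$ there is
$x'\in X_k$ with $\|x-x'\|<t$. Then $(x'-t)_+\notin I$ and
$(x'-t)_+\lesssim x$, so $y\lesssim x$ for all $y\in Y_k$. These elements $y$,
as $k$ varies, are dense in $I_+$. This proves the claim.

Let $c\in E^+\setminus I$. Put $x=cc^*$ and
$H=\overline{cIc^*}=I\cap\overline{xE^+x}$. By \eqref{large}, for $y\in I_+$ and
$\ep>0$ there is $v\in I$ with $v^*v=(y-\ep)_+$ and $vv^*\in H$. So $H$ is full
in $I$. Next let $y,e\in H_+$ with $ey=y$. The element $x'=(1-e)x(1-e)$ lies in
$\overline{xE^+x}$ but not in $I$, and $x'y=0$. By \eqref{large} there is $v$
with $v^*v=(y-\ep)_+$ and $vv^*\in\overline{x'E^+x'}$. Then $v\in H$ and
$(v^*v)(vv^*)=0$. So $H$ is stable, by \ref{quoted}(e). Taking $c=1_2$, we see
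in particular that $I$ is stable.

Thus \ref{quoted}(f) applies to $E^+$, whose quotient by $I$ is $A$ with a new
unit adjoined. Every homomorphism $A\to\cL(I)$ extends to a unital homomorphism
on that quotient. Hence $E$ is absorbing.
\end{proof}

\begin{thm}\label{lifts}
Let $A,B\in\cA$ and let $\theta:A\to B^\infty$ be a unital homomorphism.
\begin{enumerate}
\item[\rm(1)] Two lifts of $\theta$ with the same class in $KK(A,E_\theta)$ are
unitarily equivalent in $B_\infty$.
\item[\rm(2)] Let $\eta\in KK(A,E_\theta)$. Suppose that $\pi_*\eta=[\id_A]$ and
that the image of $\eta_*[1_A]$ in $K_0(B_\infty)$ is $[1]$. Then $\eta$ is the
class of a lift of $\theta$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\phi$ and $\psi$ be the lifts. Choose $E$ as in \ref{sepabs}, so large
that it contains the ranges of $j\phi$ and $j\psi$ and that $[j\phi]=[j\psi]$ in
$KK(A,E)$. By \ref{absuniq} and \ref{seq}, a unitary in $M_2(B_\infty)$
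conjugates $\phi\oplus0$ to $\psi\oplus0$. It commutes with $1\oplus0$, and its
upper left entry conjugates $\phi$ to $\psi$.

(2) Choose $E$ as in \ref{sepabs} so that $j_*\eta$ comes from $KK(A,E)$. By
\ref{absexist} there is a section $s:A\to E'$ with $[s]=j_*\eta$. The projection
$p=s(1)$ has class $[1]$ in $K_0(B_\infty)$. Represent it by projections
$p_n\in M_2(B)$. Then $[p_n]=[1]$ for large $n$. By cancellation there is
$w\in M_2(B_\infty)$ with $w^*w=1\oplus0$ and $ww^*=p$.

Since $q(p)=1\oplus0$, the element $q(w)$ is a unitary of the corner $B^\infty$.
By \eqref{exp} it lifts to a unitary $u\in B_\infty$. Replacing $w$ by
$w(u^*\oplus0)$, we obtain $q(w)=1\oplus0$, so that $w\in E'$. Now
$w^*s(\cdot)w=j\phi$ for a lift $\phi$ of $\theta$, and $[j\phi]=[s]$ in
$KK(A,E')$. Hence $[\phi]=\eta$.
\end{proof}

\section{An existence theorem}

\begin{thm}\label{exist}
Let $A\in\cA\cap\cN$ and $B\in\cA$. Every morphism of invariants
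$(\alpha_0,\alpha_1,\gamma)$ from $A$ to $B$ is induced by a unital homomorphism
$A\to B$.
\end{thm}

\begin{proof}
By the UCT choose $\kappa\in KK(A,B)$ inducing $\alpha_0$ and $\alpha_1$. By
\ref{trexist} choose $\theta:A\to\cM$ inducing $\gamma$. The classes $[\theta]$
and $(q\iota_B)_*\kappa$ induce the same map $K_0(A)\to\Aff(T(B))$. So, by
\ref{KKM},
\begin{equation}\label{compat}
[\theta]=(q\iota_B)_*\kappa\quad\text{in }KK(A,\cM).
\end{equation}

Consider the double mapping cylinder
\[
X=\{(a,f,x)\in A\oplus C([0,1],\cM)\oplus q^{-1}(\cM):
f(0)=\theta(a),\ f(1)=q(x)\}.
\]
Let $X_0\subset X$ be the subalgebra on which $x$ is a constant sequence. There
is an extension
\[
0\to C_0((0,1),\cM)\to X_0\to A\oplus B\to0.
\]
Its boundary map $KK(A,A)\oplus KK(A,B)\to KK(A,\cM)$ is, up to sign, the
difference of $\theta_*$ and $(q\iota_B)_*$. By \eqref{compat}, some element of
$KK(A,X_0)$ maps to $([\id_A],\kappa)$. Let $\xi$ be its image in $KK(A,X)$.

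Define $k:E_\theta\to X$ by $k(x)=(\pi(x),q(x),x)$, where the middle entry is a
constant function. This map identifies $J$ with the ideal
$\{(0,0,x):x\in J\}$. On the quotients it induces the inclusion of $A$ in the
mapping cylinder $\{(a,f):f(0)=\theta(a)\}$, which is a homotopy equivalence. By
the five lemma, $k_*:KK(A,E_\theta)\to KK(A,X)$ is an isomorphism. Put
$\eta=k_*^{-1}\xi$. Projecting $X$ to its first and last coordinates, we find
that $\pi_*\eta=[\id_A]$ and that the image of $\eta$ in $KK(A,B_\infty)$ is
$(\iota_B)_*\kappa$. By \ref{lifts}(2), $\eta$ is the class of a lift $\psi$ of
$\theta$.

Let $r$ be a reindexing. Since $qr^*=q$ on $q^{-1}(\cM)$, the formula
$R(a,f,x)=(a,f,r^*x)$ defines an endomorphism of $X$. It fixes $X_0$ pointwise,
so $R_*\xi=\xi$. Also $r^*$ preserves $E_\theta$, and $Rk=kr^*$. Therefore
$(r^*)_*\eta=\eta$. Thus $r^*\psi$ is another lift of $\theta$ with class
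$\eta$. By \ref{lifts}(1) it is unitarily equivalent to $\psi$.

By \ref{reindex} there is a unital homomorphism $\phi:A\to B$ such that
$\iota_B\phi$ is unitarily equivalent to some $r^*\psi$, and hence to $\psi$. As
$\iota_B$ is injective on $K$-theory, $\phi$ induces $\alpha_0$ and $\alpha_1$.
Finally, let $\tau\in T(B)$. Applying a limit trace given by the constant
sequence $\tau$, we obtain $\tau\phi=\tau\theta=\gamma(\tau)$.
\end{proof}

\section{The isomorphism theorem}

The next theorem is Schafhauser's (\cite{S24}). We prove it from \ref{lifts} by
a one-sided intertwining.

\begin{thm}\label{rigid}
Let $A,B\in\cA$. Let $\phi:A\to B$ be a unital homomorphism which is invertible
in $KK(A,B)$ and induces a bijection $T(B)\to T(A)$. Then $\phi$ is
approximately unitarily equivalent to an isomorphism.
\end{thm}

\begin{proof}
We first construct a unital homomorphism $\psi:B\to A_\infty$ with
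$\psi\phi=\iota_A$. By \ref{trexist} there is $\theta:B\to\cM_A\subset A^\infty$
inducing the inverse of the given bijection of traces. Then $\theta\phi$ and
$q\iota_A$ agree under all limit traces. By \ref{truniq}, after conjugating
$\theta$ by a unitary of $A^\infty$, we may assume that $\theta\phi=q\iota_A$.

Now $\iota_A$ takes values in $E_{\theta\phi}\subset E_\theta$. Put
$\eta=[\iota_A]\circ[\phi]^{-1}\in KK(B,E_\theta)$. Since $\pi\iota_A=\phi$, we
have $\pi_*\eta=[\id_B]$. Also $\eta_*[1_B]=[1]$. By \ref{lifts}(2), $\eta$ is
the class of a lift $\psi$ of $\theta$. Both $\psi\phi$ and $\iota_A$ are lifts
of $\theta\phi$, and their classes agree in $KK(A,E_\theta)$. The inclusion
$E_{\theta\phi}\subset E_\theta$ is the identity on the trace-kernel ideal and
induces $\phi$ on the quotients. By the five lemma it is an isomorphism on
$KK(A,\cdot)$. So \ref{lifts}(1) shows that $\psi\phi$ and $\iota_A$ are
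unitarily equivalent. After conjugating $\psi$ we have $\psi\phi=\iota_A$.

Let $\phi_\infty:A_\infty\to B_\infty$ be induced by $\phi$, and put
$\chi=\phi_\infty\psi:B\to B_\infty$. Then $\chi\phi=\iota_B\phi$. We claim that
$\chi$ and $\iota_B$ are unitarily equivalent.

A trace on $B$ is determined by its restriction to $\phi(A)$. So $q\chi$ and
$q\iota_B$ agree under all limit traces. By \ref{truniq} there is a self-adjoint
$h\in B_\infty$ such that $\chi'=\Ad e^{ih}\circ\chi$ is a lift of $q\iota_B$
and $q(h)$ commutes with $q\chi\phi(A)$. The maps $\Ad e^{ith}\circ\chi\phi$,
for $0\le t\le1$, therefore take values in $E_{q\iota_B}$. They form a homotopy
from $\iota_B\phi$ to $\chi'\phi$. Since $[\phi]$ is invertible,
$[\iota_B]=[\chi']$ in $KK(B,E_{q\iota_B})$. The claim follows from
\ref{lifts}(1).

Let $w=(w_n)$ be a sequence of unitaries with $w^*\iota_B(\cdot)w=\chi$. Then
$w$ commutes with $\phi(A)$, and $w^*bw\in\phi_\infty(A_\infty)$ for all
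$b\in B$. These are the hypotheses of \ref{quoted}(h).
\end{proof}

\begin{thm}\label{iso}
Let $A,B\in\cA\cap\cN$. Every invertible morphism of invariants from $A$ to $B$
is induced by an isomorphism.
\end{thm}

\begin{proof}
By \ref{exist} the morphism is induced by a unital homomorphism $\phi$. By the
UCT, $\phi$ is invertible in $KK(A,B)$. Apply \ref{rigid}, and note that
approximately unitarily equivalent maps induce the same morphism.
\end{proof}

\section{The range of the invariant}

\begin{df}
A \emph{datum} $(G_0,u,G_1,\Delta,\rho)$ consists of countable abelian groups
$G_0$ and $G_1$, a nonempty metrizable Choquet simplex $\Delta$, a homomorphism
$\rho:G_0\to\Aff(\Delta)$ and an element $u\in G_0$ with $\rho(u)=1$. It is
\emph{realized} by a unital simple algebra $A\in\cN$ if it is isomorphic to
$(K_0(A),[1_A],K_1(A),T(A),\rho_A)$. In that case it is also realized by
$A\otimes\cZ\in\cA\cap\cN$.
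\end{df}

\begin{thm}\label{model}
Every datum with $G_0$ torsion free is realized by an algebra $A$ in which every
finite set can be approximated arbitrarily well from a unital subalgebra which
is an Elliott--Thomsen building block.
\end{thm}

\begin{proof}
\emph{The mapping torus.}
Choose a countable dense $\Q$-subspace $V\subset\Aff(\Delta)$ containing
$\rho(G_0)$. Write $G_1=L_0/L_1$, where $L_1\subset L_0$ are countable free
abelian groups. Put
\[
H=G_0\oplus V\oplus L_1,\qquad W=V\oplus L_0,
\]
and define $\bar\rho:H\to V$ and $\partial:H\to W$ by
\[
\bar\rho(g,v,l)=\rho(g)+v,\qquad \partial(g,v,l)=(v,l).
\]
Then $\ker\partial=G_0$ and $\operatorname{coker}\partial=G_1$.

By \ref{quoted}(i) there are unital simple AF-algebras $F$ and $F'$, both with
trace simplex $\Delta$, as follows. The algebra $F$ has $K_0(F)=H$, with unit
$(u,0,0)$ and pairing $\bar\rho$. The algebra $F'$ has $K_0(F')=V\oplus W$, with
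unit $(1,0)$ and pairing $(v,w)\mapsto v$. By the same result there are
homomorphisms with the following effects on $K_0$:
\[
\begin{array}{ll@{\qquad}ll}
\beta_0:F\to F', & h\mapsto(\bar\rho h,0), &
\beta_1:F\to F', & h\mapsto(\bar\rho h,\partial h),\\[2pt]
\lambda:F'\to F', & (v,w)\mapsto(v/4,w), &
\mu:F'\to F', & (v,w)\mapsto(v/4,0),\\[2pt]
\nu:F\to F', & h\mapsto(\bar\rho h/2,0), &
\zeta:F\to F, & h\mapsto h-(0,\bar\rho h/2,0),\\[2pt]
\delta:Q\otimes F'\to F, & (v,w)\mapsto(0,v/2,0). &&
\end{array}
\]
Here $K_0(Q\otimes F')=V\oplus(\Q\otimes W)$. Each of these maps of groups
multiplies the pairing by $1$, $\frac12$ or $\frac14$, and so is positive. A
trace on an AF-algebra is determined by its values on $K_0$, so the
homomorphisms scale traces by the same factors. They are injective, because
their domains are simple. We choose them so that $\beta_0$ and $\beta_1$ are
unital and
\[
\lambda(1)+\mu(1)+\nu(1)=1_{F'},\qquad \zeta(1)+\delta(1)=1_F .
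\]

Let
\[
D=\{d\in C([0,1],F'):d(0)=\beta_0(a)\text{ and }d(1)=\beta_1(a)
\text{ for some }a\in F\},
\]
and write $\pi(d)=a$. Then $D$ is an extension of $F$ by $C_0((0,1),F')$, so
$D\in\cN$. The boundary map $K_0(F)\to K_0(F')$ is $\pm(0,\partial)$. Hence
$\pi_*$ identifies $K_0(D)$ with $G_0$, and $K_1(D)=V\oplus G_1$ is a quotient
of $K_0(F')$.

The centre of $D$ contains the scalar functions $f$ with $f(0)=f(1)$. It follows
that every irreducible representation of $D$, and every extreme trace, factors
through the evaluation at some $t\in[0,1]$. The images of these evaluations are
simple. So an element of $D$ which vanishes at no point is full, and every
extreme trace has the form $d\mapsto\tau(d(t))$ with $\tau\in\Delta$.

\emph{The endomorphism.}
Fix a unital embedding $C([0,1])\subset Q$. For $s\in[0,1]$ define
$e_s:D\to C([0,1],F')\subset Q\otimes F'$ by $e_s(d)(x)=d(sx)$. Define unital
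homomorphisms $\chi_s:D\to F$ and $\omega_t:D\to F'$ by
\[
\chi_s(d)=\zeta(\pi d)+\delta(e_s(d)),\qquad
\omega_t(d)=\lambda(d(t))+\mu(d(1-t))+\nu(\pi d).
\]
The map $\chi_0$ is the composition of $\pi$ with an endomorphism of $F$ which
is the identity on $K_0$. For $i=0,1$, both $\beta_i\chi_0$ and $\omega_i$ are
compositions of $\pi$ with unital homomorphisms $F\to F'$ which agree with
$\beta_i$ on $K_0$. By the last paragraph of \ref{quoted}, they are joined by a
path of maps of this form. Fix these two paths.

For each $s$ concatenate five paths of homomorphisms $D\to F'$, giving each one
fifth of $[0,1]$:
\[
\beta_0\chi_s\rightsquigarrow\beta_0\chi_0\rightsquigarrow\omega_0
\rightsquigarrow\omega_1\rightsquigarrow\beta_1\chi_0
\rightsquigarrow\beta_1\chi_s .
\]
The outer paths are $\beta_i\chi_{s'}$, with $s'$ moving linearly between $0$
and $s$. The middle path is $\omega_t$, and the other two are the fixed paths.
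Evaluating the concatenation at $d$ gives an element $\psi_s(d)\in D$ with
$\pi\psi_s(d)=\chi_s(d)$. The maps $\psi_s$ form a homotopy of unital
endomorphisms of $D$. Put $\psi=\psi_1$ and
\[
A=\varinjlim\,(D\xrightarrow{\psi}D\xrightarrow{\psi}\cdots)\in\cN .
\]

\emph{Simplicity.}
The map $\pi\psi=\chi_1$ is injective, because $\delta e_1$ is. Every
homomorphism in the concatenated path has a direct summand which is $\pi$
followed by an injective map. So, for $d\neq0$, the element $\psi^2(d)$ vanishes
at no point, and is therefore full. Hence $A$ is simple.

\emph{$K$-theory.}
We may compute with $\psi_0$. Since $\pi\psi_0=\chi_0$, it is the identity on
$K_0(D)$. It sends $d\in C_0((0,1),F')$ to the function
$t\mapsto\lambda(d(t))+\mu(d(1-t))$, compressed into the middle fifth of the
interval. On $K_1(C_0((0,1),F'))=K_0(F')$ it therefore acts as
$\lambda_*-\mu_*$, that is, as $(v,w)\mapsto(0,w)$. So it acts on
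$K_1(D)=V\oplus G_1$ as the projection onto $G_1$. Hence
$(K_0(A),[1],K_1(A))=(G_0,u,G_1)$.

\emph{Traces.}
For self-adjoint $d\in D$ put $\tilde d(t,\tau)=\tau(d(t))$, for $t\in[0,1]$ and
$\tau\in\Delta$. For each $t$ there is a probability measure $m_t$ on $[0,1]$
such that
\[
\widetilde{\psi(d)}(t,\tau)=\tfrac12\tilde d(0,\tau)
+\tfrac12\int\tilde d(x,\tau)\,dm_t(x)\quad\text{for all $d$ and $\tau$}.
\]
On the outer paths, $m_t$ is a rescaling of the measure induced by the trace of
$Q$. On the middle path it is the average of two point masses. On the other two
paths it is the point mass at $0$.

For fixed $\tau$, the range of $\widetilde{\psi(d)}(\cdot,\tau)$ is thus a
subinterval of the range of $\tilde d(\cdot,\tau)$, of at most half the length.
So $\widetilde{\psi^n(d)}$ converges uniformly to a function
$L(d)\in\Aff(\Delta)$ which does not depend on $t$. For each $\tau$, the map
$d\mapsto L(d)(\tau)$ is a $\psi$-invariant tracial state of $D$. This gives a
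continuous affine map $\Delta\to T(A)$.

For $a\in F_{s.a.}$, the element $d(t)=(1-t)\beta_0(a)+t\beta_1(a)$ has
$L(d)=\hat a$. So the map is injective. Let $\sigma\in T(A)$, and let $d$ be a
self-adjoint element of any stage. By the description of the extreme traces of
$D$, we have $\sigma(d)\le\max\widetilde{\psi^n(d)}$ for all $n$. Hence
$\sigma(d)\le\max L(d)$, and the map is surjective by the Hahn--Banach theorem.
For a projection $p$ over $D$, the function $\tilde p$ is independent of $t$ and
equals $\bar\rho(\pi_*[p])$. So the pairing is $\rho$.

\emph{Approximation.}
As $\psi$ is injective, it suffices to approximate a finite set
$\mathcal G\subset D$. Choose a unital finite dimensional subalgebra
$F_1\subset F$ which nearly contains $\pi(\mathcal G)$. Then choose a unital
finite dimensional subalgebra $F_2\subset F'$ which nearly contains all the
values of the elements of $\mathcal G$, and the matrix units of $\beta_0(F_1)$
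and $\beta_1(F_1)$. By perturbation of matrix units there is a unitary
$z\in C([0,1],F')$, close to $1$, with $z(i)^*\beta_i(F_1)z(i)\subset F_2$ for
$i=0,1$. The subalgebra
\[
C=\{d\in D:\pi(d)\in F_1,\ z^*dz\in C([0,1],F_2)\}
\]
is an Elliott--Thomsen building block. Given $d\in\mathcal G$, take $a\in F_1$
close to $\pi(d)$. Then take a piecewise linear function $f:[0,1]\to F_2$ close
to $z^*dz$ with $f(i)=z(i)^*\beta_i(a)z(i)$. The element $zfz^*$ lies in $C$ and
is close to $d$.
\end{proof}

\begin{thm}\label{range}
Every datum is realized by an algebra in $\cA\cap\cN$.
\end{thm}

\begin{proof}
Consider an inductive sequence of realized data with a common simplex $\Delta$,
whose connecting morphisms are the identity on $\Delta$. Realize the data in
$\cA\cap\cN$, and realize the connecting morphisms by \ref{exist}. The inductive
limit of these algebras then realizes the limit of the data.

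This has two consequences. First, we may assume that $G_0$ is finitely
generated. Second, the image of an idempotent endomorphism of a realized datum,
acting as the identity on $\Delta$, is realized.

Write $G_0=G'\oplus T$ and $u=(u',u'')$, with $G'$ free and $T$ finite. Choose
$m\ge2$ with $mT=0$. By \ref{model} there is an algebra $A'$ realizing
$(G',u',G_1\oplus T,\Delta,\rho|_{G'})$. There is also a unital simple algebra
$Y\in\cN$ with a unique trace, $K_0(Y)=\Z[1_Y]$ and $K_1(Y)=\Z/m\Z$. The algebra
$A'\otimes Y\in\cN$ is simple and has trace simplex $\Delta$. As $G'$ and $\Z$
are free, the K\"unneth formula gives
\[
K_0(A'\otimes Y)=G'\oplus\big((T\oplus G_1)\otimes\Z/m\Z\big)
=G'\oplus T\oplus G_1/mG_1 .
\]
The unit is $(u',0,0)$. The pairing is $\rho$ on $G'$, and it vanishes on
torsion. By the UCT, the inclusion $\C\to Y$ has a left inverse in $KK$. So
$K_1(A')$, and hence $G_1$, is a direct summand of $K_1(A'\otimes Y)$. By the
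second consequence above, $(G_0,(u',0),G_1,\Delta,\rho)$ is realized by some
$A\in\cA\cap\cN$.

Since $\rho(u)=1$, strict comparison shows that $u=[p]$ for a projection
$p\in M_k(A)$. Since $\hat p=1$, the corner $pM_k(A)p$ has the same traces and
the same pairing as $A$. So $pM_k(A)p\otimes\cZ$ realizes the given datum.
\end{proof}

\section{The classification theorem}

\begin{cor}\label{N1}
Every $A\in\cA\cap\cN$ belongs to $\cN_1$. In particular, $gTR(A\otimes Q)\le1$.
\end{cor}

\begin{proof}
The $K$-groups of $A\otimes Q$ are $\Q$-vector spaces. Let $A_1$ be the algebra
given by \ref{model} for the datum of $A\otimes Q$. Then $A_1\otimes Q$ realizes
the same datum and lies in $\cA\cap\cN$. By \ref{iso},
$A\otimes Q\cong A_1\otimes Q$. A matrix algebra over an Elliott--Thomsen
building block is again such a block. So $A_1\otimes Q$ satisfies the condition
of \ref{gtr}, with $C$ a building block and with $p=1$.
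\end{proof}

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item[\rm(1)] Let $A$ and $B$ be unital separable simple amenable $\cZ$-stable
\CA s satisfying the UCT, with $gTR(A\otimes Q)\le1$ and $gTR(B\otimes Q)\le1$.
Then $A\cong B$ if and only if $\Ell(A)\cong\Ell(B)$. Moreover, every
isomorphism of the invariants is induced by an isomorphism of the algebras.
\item[\rm(2)] Let $(G_0,(G_0)_+,u)$ be a countable simple weakly unperforated
ordered abelian group with order unit, and let $G_1$ be a countable abelian
group. Let $s$ be a continuous affine map from a metrizable Choquet simplex
$\Delta$ onto the state space of $(G_0,u)$. Then there is a $\cZ$-stable algebra
$A\in\cN_1$ with
\[
\Ell(A)\cong(G_0,(G_0)_+,u,G_1,\Delta,s).
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1) By \ref{gtr}, the algebras $A\otimes Q$ and $B\otimes Q$ have tracial
states. So $A,B\in\cA\cap\cN$, and \ref{iso} applies. The converse is clear.

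(2) Put $\rho(g)(\tau)=s(\tau)(g)$. By \ref{range}, the datum
$(G_0,u,G_1,\Delta,\rho)$ is realized by some $A\in\cA\cap\cN$, and $A\in\cN_1$
by \ref{N1}. It remains to compare the positive cones. In a simple weakly
unperforated group, a nonzero element is positive exactly when every state is
strictly positive on it (\cite[Theorem 6.8.5]{Bl}). As $s$ is surjective, this
means that $\rho(g)$ is strictly positive on $\Delta$. The same condition
describes the nonzero positive elements of $K_0(A)$, by strict comparison and
the faithfulness of traces.
\end{proof}

\end{document}
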